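\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}

\title[The Blow-Up Rates of Cohomogeneity-One LMCF]{The Blow-Up Rates of Cohomogeneity-One Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all blow-up rates of almost-calibrated cohomogeneity-one Lagrangian mean curvature flows in $\C^n$, $n\ge2$, that are conical at infinity. The rates are indexed by an integer $K\ge1$, and every $K$ occurs in every dimension. For $K\ge2$ the curvature grows like $(T-t)^{-K/2}$, with a logarithmic correction if $n=2$. The case $K=1$ is generic, and its rate has an explicit universal constant. The mean curvature stays bounded if and only if $K\ge2$. We also construct closed examples, including an embedded Lagrangian torus in $\C^2$ whose flow becomes singular with bounded mean curvature.
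\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lagrangian mean curvature flow (LMCF) is the proposed way of deforming a Lagrangian submanifold of a Calabi--Yau manifold into special Lagrangian ones \cite{TY,Joy}. This programme has to deal with finite-time singularities. The basic one is the neck pinch, in which a Lawlor neck shrinks to a point.

Neves \cite{Nev} found equivariant singularities, and Wood \cite{Woo} and Madnick--Wood \cite{MW} identified their Type I and Type II models. Neck pinches without symmetry are studied in \cite{LSS,LS,Sze}. The first finite-time examples with a known rate are due to Stolarski--Su \cite{SS1}. They constructed cohomogeneity-one flows with $\sup|\bA|\sim(T-t)^{-K/2}$ for $n\ge4$, $K\ge2$ and for $n=3$, $K\in\{2,3,4\}$. In \cite{SS2} they showed that the examples with $K\ge3$ have bounded mean curvature. In contrast, Lotay--Oliveira \cite{LO} proved that the mean curvature blows up at the nondegenerate neck pinches of surfaces introduced in \cite{Sze}. These results leave open the remaining values of $K$ for $n=3$, the rates for $n=2$, the rate of a typical pinch, and whether other rates exist. We answer these questions in the cohomogeneity-one class.

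Let $\Sigma\subset S^{2n-1}$ be the compact smooth link of a special Lagrangian cone of phase $0$, for instance $S^{n-1}$ or one of the group orbits used in \cite{MW,SS1}. A curve $\gamma\subset\C\setminus\{0\}$ defines the Lagrangian $L=\gamma\cdot\Sigma$, whose Lagrangian angle is the argument of the tangent to $\gamma^n$. We call a smooth LMCF $L(t)=\gamma(t)\cdot\Sigma$, $t\in[0,T)$, a \emph{neck flow} if, after a rotation,
\[
\gamma(t)^n=\{x+iu(x,t):x\in I\},\qquad \sup|u_x|<\infty,\qquad u(0,t)>0,
\]
where $I\ni0$ is an open interval. Every complete connected flow of the form $\gamma(t)\cdot\Sigma$ whose angle ranges in an interval of length less than $\pi$ is a neck flow with $I=\R$. Bounded intervals $I$ allow us to treat pieces of other flows.

Put $a(t)=\operatorname{dist}(\mathbf 0,L(t))$. The flow \emph{pinches} at $T<\infty$ if $\liminf_{t\nearrow T}a(t)=0$; no other singularity is possible. In that case $a(t)^{-1}L(t)$ converges smoothly to a rotation of the special Lagrangian $\overline L$ with profile $\operatorname{Im}\gamma^n=1$, and
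\begin{equation}\label{eq:A}
a(t)\sup|\bA_{L(t)}|\longrightarrow\max|\bA_{\overline L}|
\end{equation}
(see \cite{Woo,MW} or Lemma \ref{lem:tangent}). Here and below, suprema are taken over a fixed small ball about $\mathbf 0$. So the blow-up rate is that of $1/a(t)$. We need one condition on the limit curve:
\begin{equation}\tag{N}
u(\cdot,T)\text{ is not an odd function on any neighborhood of }x=0.
\end{equation}
Condition (N) holds automatically if $I=\R$ and $|xu_{xx}|$ is bounded for $|x|\ge1$, that is, if $|\bA|\le C/|\mathbf x|$ near infinity (Lemma \ref{lem:BU}). This includes the flows of \cite{SS1}.

\begin{theorem}\label{thm:main}
Let $n\ge2$.
\begin{enumerate}
\item \emph{(Classification)} Suppose that a neck flow pinches at $T$ and satisfies \textup{(N)}. Then there is an integer $K\ge1$, the \emph{order} of the pinch, such that as $t\nearrow T$, with $\tau=|\log(T-t)|$,
\[
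a(t)=(1+o(1))\cdot\begin{cases}
c_n\,(T-t)^{1/2}\,\tau^{-1/(n-2)}& n\ge3,\ K=1,\\
c\,(T-t)^{K/2}& n\ge3,\ K\ge2,\\
c_2\,(T-t)^{1/2}\,e^{-\sqrt{\tau/2}}& n=2,\ K=1,\\
c\,(T-t)^{K/2}\,\tau^{-K/(2K-2)}& n=2,\ K\ge2.
\end{cases}
\]
The constant $c>0$ depends on the flow. With $\gamma_E$ Euler's constant and $\mathrm B$ the beta function,
\[
c_2=2\sqrt2\,e^{-(1+\gamma_E)/2},\qquad
c_n^{\,n-2}=\frac{2^{n-1}\,\Gamma(\frac n2)\,\mathrm B(\frac12,\frac12-\frac1n)}{n(n-2)}\quad(n\ge3).
\]
\item \emph{(Mean curvature)} For such a flow, $\sup|\bH_{L(t)}|$ stays bounded as $t\nearrow T$ if and only if $K\ge2$.
\item \emph{(Existence)} For every $K\ge1$ there is a complete neck flow, with arbitrarily small oscillation of the Lagrangian angle, that has a pinch of order $K$. There is also a closed embedded Lagrangian $S^1\times S^{n-1}\subset\C^n$ whose flow has a pinch of order $K$ as its only singularity at the first singular time.
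\item \emph{(Genericity)} Consider any family of flows as in \textup{(1)} whose graphs lie over the same interval $I$ and are pairwise disjoint at equal times. Then all but countably many of them have order $K=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Items (2) and (3) with $n=K=2$ give a closed embedded surface in $\R^4$ whose mean curvature stays bounded up to the first singular time. Li--Wang \cite{LW} proved that this cannot happen in $\R^3$. Closed examples for $n\ge3$ were proposed heuristically in \cite{SS1}.
\end{remark}

\begin{remark}
We assume neither reflection symmetry of $\gamma$ nor closeness to a model solution. The ansatz $L=\gamma\cdot\Sigma$ is used throughout, however, and we prove nothing about the rates of neck pinches outside this class.
\end{remark}

\subsubsection*{Relation to the Stefan Problem}
The four types of rate in Theorem \ref{thm:main} are familiar from the melting of ice balls \cite{HV,AHV,HR}, and the two planar ones also from the Keller--Segel system \cite{CGMN,Miz2}. These works suggested the answer. The reason for the analogy is that the area enclosed by $\gamma$ in a disc solves the heat equation on $\R^n$ with a sink at the neck, as in the obstacle formulation of the Stefan problem. The area plays the role of the potential in \cite{SS1}; Neves \cite{Nev} already used an enclosed area to force singularities.

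\subsection{Outline of the Proof}
In Section \ref{sec:order} we show that the area function $M$ vanishes to finite order at $(0,T)$ and blows up to a homogeneous caloric polynomial of degree $2K$. We use a three-annulus lemma in the style of L.~Simon, as do \cite{LSS,Sze}, together with intersection comparison, which was used to classify Type II rates for the semilinear heat equation in \cite{Miz1}. Section \ref{sec:inner} relates $M$ to the size of the neck by comparing the flow with its point reflection. Section \ref{sec:mod} projects the equation for $M$ onto one fixed Laguerre polynomial and solves the resulting ODE. No spectral theory on the neck is needed.

As in \cite{SS1}, existence rests on the no-retraction theorem. In Section \ref{sec:top} we apply it to the heights of the nodal intervals of $M$, to make $K$ of them disappear at once. The classification then identifies the order. The use of ordered families for genericity follows the idea of \cite{FRS}. The appendix contains a backward uniqueness lemma and a barrier computation.

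\section{Preliminaries}\label{sec:prelim}

\subsection{Neck Flows}
Write $r=|\gamma|=(x^2+u^2)^{1/2n}$ and $\theta=\arctan u_x$. Under LMCF the normal velocity of $\gamma$ is the arclength derivative of $\theta$. This is equivalent to
\begin{equation}\label{eq:flow}
u_t=n^2r^{2n-2}\theta_x,
\end{equation}
which does not depend on $\Sigma$. On functions of $(x,t)$, the heat operator of $L(t)$ is
\[
\cP f=f_t-n^2\cos^2\theta\,(r^{2n-2}f_x)_x,\qquad\text{and}\qquad\cP\theta=0.
\]
On functions of $(r,t)$ it equals $\cL_q$ with $q=|\nabla r|^2\in[0,1]$, where
\[
\cL_qf:=f_t-q\Big(f_{rr}-\frac{f_r}r\Big)-\frac nrf_r .
\]
Note that $\cL_1$ is the radial heat operator of $\R^n$.

Let $Q_\rho(t_0)=\{r\le\rho,\ t_0-\rho^2\le t<t_0\}$. Let $\omega(\rho,t_0)$ be the oscillation of $\theta$ over the part of the flow in $Q_\rho(t_0)$.

\begin{lemma}[Interior Estimates]\label{lem:int}
Away from the ends of $I$, and for $t\ge4r^2$,
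\begin{equation}\label{eq:int}
r^{nk}|\partial_x^k\theta|\le C_k\,\omega(2r,t)\qquad(k\ge1).
\end{equation}
In particular $|\bH|\le C\omega(2r,t)/r$ and $|\bA|\le C/r$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$ at the given point. While $u$ stays bounded, the coefficient of $u_{xx}$ in \eqref{eq:flow} is bounded. Comparison with parabolas then turns the Lipschitz bound in $x$ into a $C^{1/2}$ bound in $t$. By continuity, $\frac12\le r\le2$ on a spacetime box of definite size. There \eqref{eq:flow} is uniformly parabolic with bounded gradient. The interior estimates of \cite{LSU} apply to it, and then to the linear equation $\cP\theta=0$.
\end{proof}

Thus $u$ extends smoothly to $t=T$ for $x\ne0$. By \cite{Fri}, $u(\cdot,t)$ is real analytic for $0<t<T$, and so is $u(\cdot,T)$ on $x\ne0$.

We use Sturm's theorem in the form of \cite{Ang}. Consider a solution of a linear parabolic equation with smooth coefficients on a compact, smoothly moving interval, and suppose it does not vanish at the endpoints. Then its number of zeros is finite after the initial time, does not increase, and drops whenever there is a multiple zero.

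For $\delta>0$ the function
\begin{equation}\label{eq:Bdelta}
B_\delta=e^{-(t-t_1)/\delta^2}\,(2-r^2/\delta^2)
\end{equation}
satisfies $\cL_qB_\delta>0$ for every $q$. Taking $t_1=t-\delta$, the maximum principle gives, for $f=\theta-\mathrm{const}$,
\begin{equation}\label{eq:thin}
\sup_{r\le\delta}|f(\cdot,t)|\le\sup_{\{r=\delta\}\times[t-\delta,t]}|f|+2e^{-1/\delta}\sup_{\{r\le\delta\}\times[t-\delta,t]}|f|.
\end{equation}

\begin{lemma}\label{lem:tangent}
If the flow pinches at $T$, then $a(t)=o(\sqrt{T-t})$, and $\theta$ has a limit as $(r,t)\to(0,T)$.
\end{lemma}

\begin{proof}
Since $\cP(r^2+2nt)=0$, we have $a^2\le2n(T-t)$ near $T$. Hence the functions $\lambda^{-n}u(\lambda^nx,T+\lambda^2t)$ subconverge as $\lambda\to0$, locally uniformly, and smoothly on $x\neq0$. The area ratios and $\theta$ are bounded. So the localized monotonicity formula, with weights $1$ and $\theta^2$, shows that $\bH=\mathbf x^\perp=0$ on the limit; see \cite[Theorem A]{Nev}. The limit is therefore a static pair of rays from the origin, which proves the first claim.

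Let $U(x,u)=\int_0^u(x^2+v^2)^{1/n-1}dv$. By \eqref{eq:flow},
\[
\frac d{dt}\int_{-1}^1U(x,u)\,dx=n^2\big(\theta(1,t)-\theta(-1,t)\big).
\]
The integral is continuous under uniform convergence of $u$, and the limit is static. So the two rays have the same angle. By \eqref{eq:thin}, the rescaled angles converge uniformly on bounded cylinders to this constant. Thus $\omega(\lambda,T)\to0$ along a sequence, and hence as $\lambda\to0$.
\end{proof}

Together with Lemma \ref{lem:int}, this gives the convergence to $\overline L$ and \eqref{eq:A}.

\subsection{The Area Function}\label{sec:area}
Rotate so that the limit of $\theta$ is $0$, and restrict to a cylinder $Q_{r_0}(T)$ on which $|\theta|$ is small. This subsection uses only that smallness and \eqref{eq:int}.

By \eqref{eq:int}, $x^2+u^2$ is strictly convex in $x$. So $a(t)$ is smooth, and each circle of radius $r>a$ meets $\gamma$ in two points $re^{i\phi_\pm}$ with $\phi_+<\phi_-$. Let $x_\pm$ and $\theta_\pm$ be the corresponding values of $x$ and $\theta$, and put $p_\pm=r\partial_r\phi_\pm$. Then
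\begin{equation}\label{eq:polar}
\theta_+=n\phi_++\arctan p_+,\qquad\theta_-=n\phi_-+\arctan p_--\pi,\qquad r\,\partial_t\phi_\pm=\partial_r\theta_\pm .
\end{equation}
Define $\psi=\frac\pi n+\phi_+-\phi_-$ and $J=\theta_+-\theta_-$ for $r>a$. Extend them continuously by $\psi=\frac\pi n$ and $J=0$ for $r\le a$. The \emph{area function} is
\[
M(r,t)=\int_0^r\psi(\rho,t)\,\rho\,d\rho .
\]
Up to the term $\pi r^2/2n$, it is the area of the part of the disc $|x+iu|<r^n$ below the graph, measured in the $\gamma$-plane. Clearly $|M|\le Cr^2$. By \eqref{eq:polar}, $M_t=J$. For $r>a$,
\[
J=n\psi+q\,r\psi_r,\qquad r\psi_r=p_+-p_-,
\]
where $q$ is the mean of $(1+p^2)^{-1}$ between $p_+$ and $p_-$. Writing $\cL=\cL_q$ for this $q$, we obtain
\begin{equation}\label{eq:M}
\cL M=0\qquad\text{for }r>a(t).
\end{equation}

For the static neck $u=a^n$ these functions are $\psi_a=\frac2n\arcsin\min\{1,(a/r)^n\}$ and $M_a(r)=a^2M_1(r/a)$. Integration by parts gives, as $R\to\infty$,
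\begin{equation}\label{eq:Ma}
M_1(R)=\begin{cases}m_n+o(1),\quad m_n:=\frac1{2n}\mathrm B(\frac12,\frac12-\frac1n),&n\ge3,\\ \log R+\frac12\log(2e)+o(1),&n=2.\end{cases}
\end{equation}

The point reflection $\check u(x,t)=-u(-x,t)$ also solves \eqref{eq:flow}, with $\check\theta(x)=\theta(-x)$ and $\check r(x)=r(-x)$. Put
\[
D=u-\check u,\qquad V=\theta-\check\theta .
\]

\begin{lemma}\label{lem:geom}
Let $r>a(t)$, and suppose $|\theta|\le\eta$ on $Q_{4r}(t)$. Then
\begin{enumerate}
\item $u(0,t)=a^n(1+O(\eta^2))$ and $|(a^2)'|\le C\eta$;
\item $|p_\pm|\le C(\eta+(a/r)^n)$ if $r\ge2a$;
\item $D(x_+)=2r^n\sin(n\psi/2)(1+O(\eta^2))$ and $|V(x_+)-J|\le C\eta|\psi|$.
\end{enumerate}
In particular $\psi>0$ for $r\le2a$. Condition \textup{(N)} says that $M(\cdot,T)$ does not vanish identically near $0$.
\end{lemma}

\begin{proof}
(1) follows from the slope bound and from $|a'|\le|\bH|$ at the point nearest the origin. (2) follows from \eqref{eq:polar} and $r^n|\sin n\phi_\pm|\le u(0,t)+C\eta r^n$.

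For (3), let $w_\pm=x_\pm+iu(x_\pm)$. The chord from $w_-$ to $w_+$ has an inclination $|\beta|\le\eta$ and subtends the angle $\pi-n\psi$. So $w_++w_-=2ie^{i\beta}r^n\sin(n\psi/2)$. The real part gives $|x_++x_-|\le C\eta r^n|\psi|$. Now replace $x_-$ by $-x_+$ in $u(x_+)+u(x_-)$ and in $\theta(x_+)-\theta(x_-)$, using $|u_x|+r^n|\theta_x|\le C\eta$.
\end{proof}

\subsection{Notation}
Through Section \ref{sec:mod} we fix a flow as in Theorem \ref{thm:main}(1). Constants may depend on it, and $f\sim g$ means $C^{-1}g\le f\le Cg$. We write $\|f\|_{\rho,t_0}=\sup_{Q_\rho(t_0)}|f|$, omit $t_0$ when $t_0=T$, and put $a(T)=0$. Set
\[
S(\lambda)=\|M\|_\lambda,\qquad s(\lambda)=\lambda^{-2}S(\lambda),\qquad\eta(\lambda)=\omega(\lambda,T).
\]
Then $|\theta|\le\eta(\lambda)$ on $Q_\lambda(T)$, and $s(\lambda)\to0$ by Lemma \ref{lem:tangent}.

Let $P_k(r,t)$ be the radial caloric polynomial on $\R^n$ of parabolic degree $2k$ with $P_k(0,t)=(-t)^k$. Then $P_k(1,0)\ne0$. The function $h_k(y)=P_k(y,-1)$ is a Laguerre polynomial in $y^2/4$ and has $k$ simple positive zeros.

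\section{The Order of a Pinch}\label{sec:order}

\subsection{Blow-Up Limits}
Call $f$ \emph{admissible} on a cylinder if it is a constant multiple of $M$, or if it is bounded and continuous, vanishes for $r\le2a$, and solves $\cL f=0$ for $r>2a$.

Inequality \eqref{eq:thin} holds for admissible $f$. Indeed, at a first contact of $M$ with the barrier we would have $M_r<0$, and at a first contact of $-M$ we would have $M<0$. Both force $r>2a$, where \eqref{eq:M} holds. The other case is immediate.

Call a sequence of cylinders $Q_{\rho_i}(t_i)$ \emph{degenerating} if $\rho_i\to0$, $t_i\to T$ and $a(t_i)/\rho_i\to0$.

\begin{lemma}\label{lem:limit}
Let $f_i$ be admissible on degenerating cylinders, with $|f_i|\le1$. Rescale the cylinders to $Q_1(0)$. Then a subsequence converges, smoothly on compact subsets of $\{0<r<1,\,-1<t\le0\}$, to a radial solution $f$ of the heat equation on $B_1^n\times(-1,0]$. Moreover $\|f_i\|_{\rho,0}\to\|f\|_{\rho,0}$ for each $\rho<1$.

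Likewise, if $g_i=C_i(\theta-C_i')$ satisfies $|g_i|\le1$, then its two branches subconverge to such solutions $g_\pm$, and $\|g_i\|_{\rho,0}\to\max_\pm\|g_\pm\|_{\rho,0}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:geom}(1), $a/\rho_i\to0$ on the whole cylinder. By Lemmas \ref{lem:int} and \ref{lem:geom}(2), $p_\pm\to0$ smoothly for $r>0$, so the operators converge there to $\cL_1$. The limit is bounded and caloric off the axis, which is removable because $n\ge2$. For the norms, apply \eqref{eq:thin}, let $i\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{lemma}[Three Scales]\label{lem:three}
Let $d>0$, $d\notin2\mathbb Z$. For every sufficiently small $\mu>0$ there is $\epsilon>0$ with the following property. If $\rho,\ T-t_0,\ a(t_0)/\rho\le\epsilon$ and $f$ is admissible on $Q_\rho(t_0)$, then
\[
\|f\|_{\mu\rho,t_0}\ge\mu^d\|f\|_{\rho,t_0}\quad\Longrightarrow\quad\|f\|_{\mu^2\rho,t_0}\ge\mu^d\|f\|_{\mu\rho,t_0}.
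\]
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:limit} yields a radial caloric $f$ with $|f|\le1$, with $N:=\|f\|_{\mu,0}\ge\mu^d$, and with $\|f\|_{\mu^2,0}\le\mu^dN$. Let $2k<d<2k+2$. Then $f=P+O((r^2+|t|)^{k+1})$ for a polynomial $P$ of parabolic degree at most $2k$. Since $\|P\|_{\mu^2,0}\ge c\mu^{2k}\|P\|_{\mu,0}$,
\[
\|f\|_{\mu^2,0}\ge c\mu^{2k}(N-C\mu^{2k+2})-C\mu^{4k+4}\ge c\mu^{2k}\big(1-C'\mu^{2k+2-d}\big)N .
\]
The constants depend only on $n$ and $d$. For small $\mu$ the right side exceeds $\mu^dN$, a contradiction.
\end{proof}

\subsection{Finiteness of the Order}

\begin{proposition}\label{prop:finite}
The number $d_*=\liminf_{\lambda\to0}\log S(\lambda)/\log\lambda$ is finite.
\end{proposition}

\begin{proof}
By (N) there are arbitrarily small $r$ with $M(r,T)\ne0$. Fix one, $r_1$. By Sturm's theorem on $[2a(t),r_1]$, for all $t$ near $T$ the function $M(\cdot,t)$ has a fixed number $N$ of zeros in $(0,r_1]$, all simple. Put $j=N+1$ and $d=2j+1$.

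\emph{Step 1: comparison functions.} Let $\lambda<r_1$ be small. For $P\in\operatorname{span}(P_0,\dots,P_j)$, solve $\cL f=0$ in $Q_\lambda(T)\cap\{r>2a\}$ with parabolic boundary values
\[
\chi_0(r/a(t))\,P\big(r/\lambda,(t-T)/\lambda^2\big).
\]
Here $\chi_0$ is a cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Extended by zero, these solutions form a $(j+1)$-dimensional space $\mathcal W$ of admissible functions, and $\|f\|_\lambda\le\|P\|_{1,0}$.

As $\lambda\to0$, the rescaled $f$ converges off the axis to $P$. Indeed, any limit is bounded and caloric, and it attains the boundary values of $P$ off the axis. Also $\|P\|_{\mu,0}\ge c\mu^{2j}\|P\|_{1,0}$. So we can fix $\mu$, and then $\lambda$, such that $\|f\|_{\mu\lambda}\ge\mu^d\|f\|_\lambda$ for all $f\in\mathcal W$. Iterating Lemma \ref{lem:three} gives
\begin{equation}\label{eq:W}
\|f\|_{R\rho}\le CR^d\|f\|_\rho\qquad(f\in\mathcal W,\ \rho\le R\rho\le\lambda).
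\end{equation}

\emph{Step 2: few zeros.} Choose $r_2<\lambda$ with $M(r_2,T)\ne0$. Choose $t_2$ near $T$ such that $M(r_2,\cdot)\ne0$ on $[t_2,T]$. There is $\epsilon>0$ such that, for all $f\in\mathcal W$ with $\|f\|_\lambda=1$, the function $M-\epsilon f$ has at most $N$ zeros in $[2a,r_2]$ at time $t_2$, and none at the two endpoints for $t\ge t_2$. By Sturm's theorem it has at most $N$ zeros there at all later times.

\emph{Step 3: many zeros.} Let $\lambda_i\to0$. Choose $f_i\in\mathcal W$ with $\|f_i\|_\lambda=1$ that vanishes at the $j$ points $(k\lambda_i,T-\lambda_i^2)$, $1\le k\le j$. By \eqref{eq:W} and Lemma \ref{lem:limit}, the rescalings of $f_i/\|f_i\|_{\lambda_i}$ subconverge to a nonzero radial caloric polynomial of degree at most $2j$. At time $-1$ it is a nonzero polynomial in $r^2$ of degree at most $j$ that vanishes at $r=1,\dots,j$. So it changes sign at each of these points. Moreover $\|f_i\|_{\lambda_i}\ge c\lambda_i^d$ by \eqref{eq:W}.

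If $d_*=\infty$, then $M$ is negligible against $\epsilon f_i$ at scale $\lambda_i$. Then $M-\epsilon f_i$ has at least $j>N$ zeros, contradicting Step 2.
\end{proof}

\begin{proposition}\label{prop:order}
We have $d_*=2K$ for an integer $K\ge1$. For every $\epsilon>0$,
\begin{equation}\label{eq:growth}
C_\epsilon^{-1}R^{2K-2-\epsilon}\le\frac{s(R\lambda)}{s(\lambda)}\le C_\epsilon R^{2K-2+\epsilon}\qquad(\lambda\le R\lambda\le r_0).
\end{equation}
As $\lambda\to0$, the functions $M(\lambda r,T+\lambda^2t)/S(\lambda)$ subconverge, smoothly on $\{r>0,\,t\le0\}$, and every limit is $\pm P_K/\|P_K\|_{1,0}$.
\end{proposition}

\begin{proof}
Let $d\notin2\mathbb Z$, take $\mu$ from Lemma \ref{lem:three}, and consider the inequality $S(\mu^{i+1})\ge\mu^dS(\mu^i)$. If it holds for one large $i$, it holds for all larger $i$. So it holds for all large $i$ when $d>d_*$, and fails for all large $i$ when $d<d_*$. As $S$ is monotone, this gives \eqref{eq:growth} with $d_*$ in place of $2K$.

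By Lemma \ref{lem:limit}, each limit is an ancient radial caloric function $f$ with $\|f\|_{1,0}=1$. It satisfies $\|f\|_{R,0}\le C_\epsilon\max_\pm R^{d_*\pm\epsilon}$ for all $R>0$. So it is a polynomial, homogeneous of degree $d_*$, and $d_*$ is even. Finally $d_*\ge2$, since $|M|\le Cr^2$.
\end{proof}

We call $K$ the order of the pinch. Recall that $\psi=M_r/r$ and $J=M_t$. So Proposition \ref{prop:order} and Lemma \ref{lem:geom}(3) give, for each $\delta>0$ and all small $\lambda$,
\begin{equation}\label{eq:outer}
|\psi|+|J|+|V|\le C_\delta\,s(\lambda)\qquad\text{on }Q_{4\lambda}(T)\cap\{r\ge\delta\lambda\}.
\end{equation}

\section{Inner Region Estimates}\label{sec:inner}

We now extend the bound on $V$ in \eqref{eq:outer} across the neck.

\subsection{Decay of the Oscillation}

\begin{lemma}\label{lem:osc}
For each $\sigma\in(0,2)$ there are $\mu\in(0,1)$ and $\epsilon,C>0$ such that, whenever $\rho,\ T-t_0,\ a(t_0)/\rho\le\epsilon$,
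\[
\omega(\mu\rho,t_0)\le\mu^\sigma\omega(\rho,t_0)+C\sup_{Q_\rho(t_0)\cap\{r\ge\rho/2\}}|V|.
\]
\end{lemma}

\begin{proof}
A radial caloric function on $Q_1(0)$ that is bounded by $1$ has oscillation at most $C_n\mu^2$ on $Q_\mu(0)$. Fix $\mu$ with $C_n\mu^2<\mu^\sigma$. If the lemma fails, there are degenerating cylinders on which $\omega(\mu\rho)>\mu^\sigma\omega(\rho)$ and the supremum of $|V|$ is $o(\omega(\rho))$. Apply Lemma \ref{lem:limit} to $\theta$, minus one of its values, divided by $\omega(\rho)$. The two limits $g_\pm$ agree for $r>\frac12$, hence everywhere by analyticity. So $\omega(\mu\rho)/\omega(\rho)\le C_n\mu^2+o(1)$, a contradiction.
\end{proof}

Take $t_0=T$ and $\sigma=\frac32$. By \eqref{eq:outer}, $\eta(\mu\lambda)\le\mu^{3/2}\eta(\lambda)+Cs(\lambda)$. Iterating and using \eqref{eq:growth}, we find
\begin{equation}\label{eq:eta}
\eta(\lambda)\le Cs(\lambda)\quad(K=1),\qquad\eta(\lambda)\le C\lambda^{3/2}\quad(K\ge2).
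\end{equation}
In both cases $\eta(\lambda)\le Cs(\lambda)^\kappa$ with $\kappa=1/(2K)$.

\subsection{Comparison with the Static Neck}

\begin{proposition}\label{prop:inner}
Let $t=T-\lambda^2$ with $\lambda$ small, and write $s=s(\lambda)$ and $a=a(t)$. For $r\le\lambda$,
\begin{gather}
|\psi-\psi_a|+|J|\le C(s^\kappa\psi_a+s),\label{eq:inner}\\
|\bH|\le C\big(\eta(6\lambda)/\lambda+s/a\big).\label{eq:H}
\end{gather}
\end{proposition}

\begin{proof}
Let $N(\lambda)=\sup\{|V|:r\le\lambda,\ \lambda^2\le T-t\le4\lambda^2\}$. The main point is that $N(\lambda)\le Cs(\lambda)$. Rescale so that $\lambda=1$ and $T=0$. Put $\eta=\eta(6\lambda)\le Cs^\kappa$ and $W=N(\lambda)+N(2\lambda)$. Then $|V|\le W$ for $r\le1$ and $-16\le t\le-1$.

\emph{Step 1: $cs\le a(t_0)\le Cs^{1/2}$ for $t_0\in[-9,-1]$.} The upper bound follows from $M(a,t)=\pi a^2/2n$. For the lower bound, take $\mu\le\frac14$ from Lemma \ref{lem:three} with $d=1$. Since $P_K(0,t_0)\ge1$, there is $\rho_1>0$ such that $P_K$ varies by a factor of at most $2$ on each $Q_{\rho_1}(t_0)$. By Proposition \ref{prop:order} and Lemma \ref{lem:limit},
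\[
\|M\|_{\mu\rho_1,t_0}\ge\mu\|M\|_{\rho_1,t_0}\ge cs .
\]
We can iterate Lemma \ref{lem:three} down to a scale $\rho\sim a(t_0)$. There $cs\rho\le\|M\|_{\rho,t_0}\le C\rho^2$, which gives the claim.

\emph{Step 2: the equation for $V$.} Let $\sigma=2-\kappa/2$. Iterating Lemma \ref{lem:osc} gives
\begin{equation}\label{eq:om}
\omega(\rho,t_0)\le C(\eta\rho^\sigma+W)\qquad(a(t_0)\le\rho\le1,\ -9\le t_0\le-1).
\end{equation}
Since $\theta$ and $\check\theta$ solve the heat equations of their own flows,
\[
n^{-2}\cP V=(\cos^2\theta-\cos^2\check\theta)\,(\check r^{2n-2}\check\theta_x)_x+\cos^2\theta\,\big((r^{2n-2}-\check r^{2n-2})\check\theta_x\big)_x .
\]
We have $\check r\sim r$ and $r^{2n}-\check r^{2n}=D(u+\check u)$. For $r\le\frac18$,
\[
|\cos^2\theta-\cos^2\check\theta|\le C\eta W,\quad|u+\check u|\le C\eta|x|,\quad|D_x|\le CW,\quad|D|\le C(a^n+W|x|),
\]
and $|(u+\check u)_x|\le C\eta$. With \eqref{eq:int} and \eqref{eq:om}, for $-9\le t\le-1$,
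\[
|\cP V|\le C\eta\,r^{-2}\,\omega(4r,t)\big((a/r)^n+W\big)\le C\eta\,r^{-2}(a^\sigma+W).
\]
Let $\nu=\kappa/2$. By Step 1, $r^{-\nu}\le Cs^{-\nu}$ and $a^\sigma\le Cs^{1-\kappa/4}$. Hence
\[
|\cP V|\le C(s^{\nu}W+s)\,r^{\nu-2}.
\]

\emph{Step 3: the maximum principle.} We have $\cP(2-r^\nu)\ge\nu^2r^{\nu-2}$. Use \eqref{eq:outer} on $r=\delta$, and the barrier \eqref{eq:Bdelta} with $t_1=-9$. On $\{r\le\delta\}\times[-9,-1]$ we obtain
\[
|V|\le C_\delta s+WB_\delta+C(s^\nu W+s)(2-r^\nu).
\]
Together with \eqref{eq:outer} for $r\ge\delta$, this gives
\[
N(\lambda)\le C_\delta s(\lambda)+\big(Cs(\lambda)^\nu+2e^{-5/\delta^2}\big)\big(N(\lambda)+N(2\lambda)\big).
\]
Recall that $s(2\lambda)\le Cs(\lambda)$ and $s(\lambda)\to0$. Fix $\delta$ small. Then $X=N/s$ satisfies $X(\lambda)\le C+\frac12X(2\lambda)$ for all small $\lambda$. So $X$ is bounded, and $W\le Cs$.

\emph{Step 4: conclusion.} Now $D=2u(0,t)+O(s|x|)$, so Lemma \ref{lem:geom} gives
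\[
\sin(n\psi/2)=(a/r)^n(1+O(\eta^2))+O(s),\qquad|J|\le C(s+\eta|\psi|)\qquad(a<r\le1).
\]
This implies \eqref{eq:inner}; for $r\le2a$ we use that $\arcsin$ is $\frac12$-H\"older. Finally \eqref{eq:H} follows from Lemma \ref{lem:int} and \eqref{eq:om}, since $\sigma\ge1$.
\end{proof}

\section{Modulation Equations}\label{sec:mod}

Let $\lambda=\sqrt{T-t}=e^{-\tau/2}$, $y=r/\lambda$, $\alpha=a/\lambda$, $\Lambda=\log(1/\alpha)$ and $s=s(\lambda)$. Primes on functions of time now denote $d/d\tau$. Let $\chi(r)$ be a cutoff supported in a small interval $[0,r_1)$ and equal to $1$ near $0$, and put $m(y,\tau)=\lambda^{-2}\chi M$. Define
\[
\langle f,g\rangle=\int_0^\infty fg\,y^{n-1}e^{-y^2/4}\,dy,\qquad\cH=\partial_y^2+\Big(\frac{n-1}y-\frac y2\Big)\partial_y .
\]
The operator $\cH$ is symmetric, and $\cH h_k=-kh_k$. Since $M_t=J$,
\begin{equation}\label{eq:m}
m_\tau=(\cH+1)m-\chi E+(\text{cutoff terms}),\qquad E:=y^{1-n}(y^n\psi)_y-J .
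\end{equation}
The cutoff terms live where $y\ge ce^{\tau/2}$ and contribute $O(e^{-ce^\tau})$ to the integrals below. We omit them, and we write $E$ for $\chi E$. For $y\ge2\alpha$ we have $E=(1-q)(p_+-p_-)$ and $p_+-p_-=(J-n\psi)/q$. With $p=\max|p_\pm|$ this gives
\begin{equation}\label{eq:E}
|E|\le Cp^3,\qquad|E|\le Cp^2(|\psi|+|J|).
\end{equation}
For $y\ge1$, \eqref{eq:growth}, \eqref{eq:outer}, \eqref{eq:eta} and Lemma \ref{lem:geom}(2) give
\begin{equation}\label{eq:far}
|m|+|\psi|+|J|\le Csy^C,\qquad p\le C(\alpha+s^\kappa y^C).
\end{equation}

\subsection{The Leading Mode}
Put $b(\tau)=\langle m,h_K\rangle/\langle h_K,h_K\rangle$.

\begin{lemma}\label{lem:b}
We have $b\sim s$, and $m/b\to h_K$ smoothly on compact subsets of $y>0$. Moreover
\[
b=(1+o(1))\,m_n\alpha^2\quad(n\ge3),\qquad b=(1+o(1))\,\alpha^2\Lambda\quad(n=2).
\]
\end{lemma}

\begin{proof}
Proposition \ref{prop:order}, \eqref{eq:far} and dominated convergence give $|b|\sim s$ and $m/b\to h_K$. Integrating \eqref{eq:inner},
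\begin{equation}\label{eq:mMa}
m(y)=(1+o(1))M_\alpha(y)+O(sy^2)\qquad(y\le1).
\end{equation}
For fixed $y$, \eqref{eq:Ma} shows that $M_\alpha(y)$ is asymptotic to $m_n\alpha^2$ if $n\ge3$, and to $\alpha^2\Lambda$ if $n=2$. Divide \eqref{eq:mMa} by $b$, let $\tau\to\infty$, and then let $y\to0$, using $h_K(0)=1$.
\end{proof}

\begin{corollary}\label{cor:zeros}
There is $r_2>0$ such that, for $t$ near $T$, the function $M(\cdot,t)$ has exactly $K$ zeros in $(0,r_2]$. All of them are $O(\sqrt{T-t})$.
\end{corollary}

\begin{proof}
The function $M_\alpha(y)/y^2$ is nonincreasing. So for $y\le\delta$ and large $\tau$, \eqref{eq:mMa} gives $m\ge(c\delta^{-2}-C)sy^2$, which is positive if $\delta$ is small. For $R\lambda\le r\le r_2$, with $R$ large and $r_2$ small, Proposition \ref{prop:order} at scale $r$ and $P_K(1,0)\neq0$ give $M\ne0$. For $\delta\le y\le R$ use $m/b\to h_K$.
\end{proof}

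\subsection{The Sink at the Neck}
When $n=2$ we need a second test function. In this dimension $\cH\log y=-\frac12$, so
\[
(\cH+K)(h_K\log y)=-\tfrac12h_K+2\partial_yh_K/y .
\]
The last term lies in the span of $h_0,\dots,h_{K-1}$, on which $\cH+K$ is invertible. So there is an even polynomial $g$ such that $G=-h_K\log y+g$ satisfies
\[
(\cH+K)G=\tfrac12h_K,\qquad\langle G,h_K\rangle=0 .
\]
Put $e_K=g(0)+\frac12\log(2e)$. For $K=1$ we have $h_1=1-y^2/4$ and $g=-1+c\,h_1$, where
\[
c=\tfrac12\int_0^\infty(1-z)^2\log(4z)\,e^{-z}dz=\log2+\tfrac12(1-\gamma_E).
\]
Hence $e_1=\frac32\log2-\frac12\gamma_E$.

\begin{lemma}\label{lem:sink}
There is $\beta>0$ such that $\langle E,h_K\rangle=\frac2n\alpha^n+O(\alpha^{2+\beta})$. If $n\ge3$ and $K=1$, the error is $O(\alpha^{n+\beta})$. If $n=2$, then $\langle E,G\rangle=\alpha^2(\Lambda+e_K+o(1))$.
\end{lemma}

\begin{proof}
We let $\beta>0$ decrease from line to line. Let $\varphi$ be $h_Ke^{-y^2/4}$ or $Ge^{-y^2/4}$, and split the integral at $\rho=\alpha^{1-1/n}$.

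For $y\le\rho$ we have $\psi_\alpha\ge c\alpha$, while $s\le C\alpha^2\Lambda$. So \eqref{eq:inner} gives $|\psi-\psi_\alpha|+|J|\le C\alpha^\beta\psi_\alpha$ there. Integrating by parts,
\[
\int_0^\rho E\varphi\,y^{n-1}dy=\rho^n\psi_\alpha(\rho)\varphi(\rho)-\int_0^\rho y^n\psi_\alpha\,\partial_y\varphi\,dy+O(\alpha^{n+\beta}).
\]
Also $\rho^n\psi_\alpha(\rho)=\frac2n\alpha^n(1+O(\alpha^2))$. For the first test function $\varphi=1+O(y^2)$, and the right side is $\frac2n\alpha^n+O(\alpha^{n+\beta})$. For the second, $\varphi=-\log y+g(0)+O(y^2|\log y|)$, and by \eqref{eq:Ma} the right side is
\[
\alpha^2(g(0)-\log\rho)+M_\alpha(\rho)+o(\alpha^2)=\alpha^2(\Lambda+e_K+o(1)).
\]

For $\rho\le y\le1$ we have $p\le C(\alpha+s^\kappa)$ and $|\psi|+|J|\le C((\alpha/y)^n+s)$. With \eqref{eq:E} and \eqref{eq:far}, the integral over $y\ge\rho$ is $O(\alpha^{2+\beta})$. If $n\ge3$ and $K=1$, Lemma \ref{lem:p} gives the better bound $p\le C(\alpha/y)^n(1+y)^{n+1}$. Then this integral is $O(\alpha^{3n}\rho^{-2n})=O(\alpha^{n+2})$.
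\end{proof}

\subsection{Integration of the ODE}

\begin{proposition}\label{prop:rates}
The radius $a(t)$ has the asymptotics stated in Theorem \ref{thm:main}(1).
\end{proposition}

\begin{proof}
By \eqref{eq:m},
\begin{equation}\label{eq:ode}
b'=(1-K)b-\langle E,h_K\rangle/\langle h_K,h_K\rangle .
\end{equation}

\emph{Case 1: $n\ge3$, $K\ge2$.} Here $b'/b=1-K+O(b^\beta)$ for some $\beta>0$, and $b$ decays exponentially by \eqref{eq:growth}. So $e^{(K-1)\tau}b$ has a positive limit. Now use Lemma \ref{lem:b}.

\emph{Case 2: $n\ge3$, $K=1$.} We have $\langle h_1,h_1\rangle=\frac2n\,2^{n-1}\Gamma(\frac n2)$. So $b'=-(1+o(1))(b/m_n)^{n/2}/(2^{n-1}\Gamma(\frac n2))$, that is,
\[
\frac d{d\tau}\Big(\frac b{m_n}\Big)^{1-n/2}\longrightarrow\frac{n-2}{2^nm_n\Gamma(\frac n2)}=c_n^{2-n}.
\]
Hence $\alpha^{2-n}/\tau\to c_n^{2-n}$.

\emph{Case 3: $n=2$.} Now $\langle h_K,h_K\rangle=2$. Put $\ell=-\log(e^{(K-1)\tau}b)$. By \eqref{eq:ode} and Lemmas \ref{lem:b} and \ref{lem:sink},
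\begin{equation}\label{eq:ell}
\ell'=\frac{\alpha^2}{2b}\big(1+O(\alpha^\beta)\big)=\frac{1+o(1)}{2\Lambda},\qquad2\Lambda-\log\Lambda=(K-1)\tau+\ell+o(1).
\end{equation}
Let $\zeta=\langle m,G\rangle/b$. Then $\zeta\to\langle h_K,G\rangle=0$. As $m=O(y^2)$ at the origin, we may integrate by parts against $G$, and \eqref{eq:m} gives
\[
\langle m,G\rangle'=(1-K)\langle m,G\rangle+b-\langle E,G\rangle .
\]
Therefore $\zeta'=1-\langle E,G\rangle/b+\zeta\ell'$. By Lemma \ref{lem:sink} and \eqref{eq:ell}, this reads
\begin{equation}\label{eq:key}
2\ell'\,(\Lambda+e_K+o(1))=1-\zeta'.
\end{equation}

Suppose $K\ge2$. Then \eqref{eq:ell} gives $\ell=O(\log\tau)$ and $2\Lambda=(K-1)\tau+O(\log\tau)$. So \eqref{eq:key} becomes
\[
(K-1)\ell'=\frac1\tau-\frac{\zeta'}\tau+O\Big(\frac{\log\tau}{\tau^2}\Big).
\]
The integral of $\zeta'/\tau$ converges, by parts. Thus $\ell-\frac{\log\tau}{K-1}$ has a limit, and $\alpha^2=(1+o(1))b/\Lambda$ is asymptotic to a positive multiple of $e^{-(K-1)\tau}\tau^{-K/(K-1)}$.

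Suppose $K=1$. Then $\ell$ increases to $\infty$, and $2\Lambda=\ell+\log(\ell/2)+o(1)$. Integrating \eqref{eq:key},
\[
\tau=\tfrac12\ell^2+\ell\log(\ell/2)+(2e_1-1)\ell+o(\ell)=2\big(\Lambda+e_1-\tfrac12\big)^2+o(\Lambda).
\]
So $\Lambda=\sqrt{\tau/2}-e_1+\frac12+o(1)$. Finally $e^{e_1-1/2}=c_2$.
\end{proof}

\section{The Topological Argument}\label{sec:top}

\subsection{The Initial Data}
Fix $K\ge1$ and a small $\epsilon>0$. Let $\chi$ now be a cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $R$ put
\[
\mathcal M(r)=\int_0^r\chi(2\rho/R)\,\psi_1(\rho)\,\rho\,d\rho ,
\]
which equals a constant $\mathcal M_\infty$ for $r\ge R$. Let $\upsilon$ be smooth and nondecreasing, with $\upsilon(r)=r$ for $r\le2$, and constant for $r\ge3$. For $z=(z_1,\dots,z_K)$ with $0<z_1<\dots<z_K\le1$ and for small $\delta>0$, define
\begin{gather*}
\Pi_z(r)=\prod_{k=1}^K\big(z_k^2-\upsilon(r)^2\big),\qquad a_0^2\,\mathcal M_\infty=\delta\,\Pi_z(0),\\
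M^0(r)=a_0^2\,\mathcal M(r/a_0)+\delta\big(1-\chi(r/Ra_0)\big)\big(\Pi_z(r)-\Pi_z(0)\big).
\end{gather*}
With $\psi^0=M^0_r/r$, let $\gamma^z$ be the curve $\phi_+=\psi^0/2$, $\phi_-=\pi/n-\psi^0/2$, $r\ge a_0$. It is the static neck for $r\le Ra_0/2$ and a fixed pair of rays for $r\ge3$. Its area function is $M^0$. Its angle and all scale-invariant derivatives of the angle are $O(R^{-n}+\delta)$.

Fix $R$, and then $\delta$, so that $|\theta|\le\epsilon$ and $2Ra_0<z_1$ for all $z$. This is possible because $a_0\le C\sqrt\delta\,z_1$. Then $M^0>0$ on $(0,2Ra_0]$ and $M^0=\delta\Pi_z$ for $r\ge2Ra_0$. So the zeros of $M^0$ in $(0,2]$ are $z_1,\dots,z_K$, they are simple, and $|M^0(2)|\ge\delta$.

We run the flow in one of two settings.

\emph{The complete case.} By standard theory (compare \cite[Theorem 4.1]{Nev}), $\gamma^z$ generates a neck flow with $|\theta|\le\epsilon$, which exists until it pinches.

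\emph{The closed case.} Take $\Sigma=S^{n-1}$. Join the two rays by a fixed arc in $\{r\ge10,\ 0\le\arg\gamma\le\pi/n\}$ to form a smooth embedded loop. The loop lies in an open half-plane through $0$. Under the flow it stays there and stays embedded, so $L(t)$ is an embedded $S^1\times S^{n-1}$.

We use pseudolocality \cite[Theorem 1.5]{INS}: an embedded flow with bounded area ratios that is initially a graph with small Lipschitz constant in a ball remains such a graph in a smaller ball for a definite time. Hence there is a time $t_1>0$, independent of $z$, up to which the part $r\ge5$ stays uniformly smooth and $|\theta|\le2\epsilon$ on $r=5$. By the maximum principle, the part $r\le5$ is a neck flow with $|\theta|\le2\epsilon$. So a singularity before $t_1$ can only be a pinch at the origin.

In both cases the flow depends continuously on $z$ before it pinches. The bounds on the initial data make \eqref{eq:int} valid down to $t=0$, with $C_k\epsilon$ on the right. So Subsection \ref{sec:area} applies on $r\le2$. Since $|M_t|=|J|\le1$, we may choose $t_1$ so that also
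\begin{equation}\label{eq:lateral}
|M(2,t)|\ge\delta/2\qquad(t\le t_1).
\end{equation}
By analyticity, any pinch before $t_1$ satisfies (N).

\subsection{Nodal Intervals}
Let $T^*(z)\le t_1$ be the largest time such that, on $[0,T^*)$, the flow is smooth and $M$ has $K$ simple zeros $z_1(t)<\dots<z_K(t)$ in $(0,2]$. By Sturm's theorem there are no further zeros. Put $z_0=0$ and
\[
H_i(z,t)=\max_{[z_{i-1}(t),\,z_i(t)]}|M(\cdot,t)|\qquad(1\le i\le K).
\]
At a maximum point $\psi=0$, so $r>2a$ and \eqref{eq:M} applies. Hence $H_i$ is nonincreasing in $t$. It is also $1$-Lipschitz in $t$. Let $H_i(z)$ be its limit as $t\nearrow T^*(z)$.

\begin{lemma}\label{lem:die}
For every $\delta'>0$ there is $\epsilon'>0$, independent of $z$, such that $\min_iH_i(z,t)<\epsilon'$ implies $T^*(z)<t+\delta'$.
\end{lemma}

\begin{proof}
Otherwise there are parameters $z^k$, an index $i$, and an open time interval $I'$ preceding all $T^*(z^k)$, such that $H_i(z^k,\cdot)\to0$ on $I'$. Pass to a subsequence so that the radii converge uniformly to $a^\infty(t)$ and the area functions converge uniformly to $M^\infty$. The convergence is smooth for $r>a^\infty$, where $M^\infty$ solves an equation $\cL_qM^\infty=0$ with $0<q\le1$. Also \eqref{eq:lateral} holds for $M^\infty$.

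Suppose $a^\infty>0$ on some subinterval. By Sturm's theorem there is a time in it at which all zeros of $M^\infty$ in $(0,2]$ are simple. At that time every $H_i(z^k,\cdot)$ has a positive limit, a contradiction.

Suppose $a^\infty\equiv0$. At each time $M^\infty$ changes sign at most $K$ times in $(0,2]$. Choose a time at which the number of sign changes is maximal. These sign changes persist at nearby times, and no further one can appear closer to the origin. So $M^\infty$ has one sign, say $M^\infty\ge0$, on a rectangle $(0,r_1]\times I''$, and it does not vanish on $r=r_1$. By the strong maximum principle it is positive in the rectangle.

Take $t'$ in the interior of $I''$, and let $B=r\,(t-t'+r^2/2n)$. Where $B>0$,
\[
\cL_qB=-\frac{n-q}{r^2}\,B-\frac{2qr}n<0 .
\]
For small $r_2$ we have $B\le0$ on $[0,r_2]$ at the time $t'-r_2^2/2n\in I''$. So $M^\infty\ge cB$ on $[0,r_2]$ from that time until shortly after $t'$. For $t>t'$ this contradicts $|M^\infty|\le Cr^2$.
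\end{proof}

\begin{proposition}\label{prop:exist}
For some $z$ the flow has a pinch of order $K$ before time $t_1$.
\end{proposition}

\begin{proof}
We have $H_1(z,0)\le Cz_1^2$. By Lemma \ref{lem:die} we can fix $\varsigma>0$ such that $T^*(z)<t_1$ whenever $z_K=\varsigma$. These $z$ form the interior of the $(K-1)$-simplex
\[
\Delta=\Big\{w_i:=z_i-z_{i-1}\ge0,\ \ \sum w_i=\varsigma\Big\}.
\]
The functions $M^0$ and $H_i(z,0)$ extend continuously to $\Delta$, and $H_i(z,0)=0$ exactly when $w_i=0$. On $\partial\Delta$ put $H_i(z)=H_i(z,0)$. Write $H=(H_1,\dots,H_K)$.

\emph{For each $z$ some $H_i(z)$ vanishes.} This is clear on $\partial\Delta$, so let $z$ be interior. If the flow pinches at $T^*$, then $z_1(t)\to0$ by Corollary \ref{cor:zeros}, so $H_1(z)=0$. Suppose it does not pinch, and that all $H_i(z)>0$. Then $M$ still has $K$ sign changes shortly after $T^*$. The number of zeros does not drop, so all zeros at time $T^*$ are simple. This contradicts the maximality of $T^*$.

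\emph{The map $H$ is continuous.} Let $z$ be interior and $\delta'>0$. Choose $t\in(T^*(z)-\delta',T^*(z))$ with $\min_iH_i(z,t)<\epsilon'$. For $z'$ near $z$ we have $T^*(z')>t$, and $H_i(z',t)$ is close to $H_i(z,t)$. Then $T^*(z')<t+\delta'$ by Lemma \ref{lem:die}. The Lipschitz bound gives $|H_i(z')-H_i(z)|\le3\delta'$. As $z'$ tends to a point of $\partial\Delta$, Lemma \ref{lem:die} gives $T^*(z')\to0$, and continuity follows in the same way.

If $H$ had no zero, then $\varsigma H/\sum H_i$ would be a continuous map $\Delta\to\partial\Delta$ sending each facet to itself. Its restriction to $\partial\Delta$ would be linearly homotopic to the identity, which is impossible. So $H(z)=0$ for some $z$, necessarily interior. (For $K=1$ this is the first claim above.)

For this $z$ we have $H_1(z,t)\ge\pi a^2/2n$, so the flow pinches at $T=T^*(z)$. The function $M(\cdot,T)$ vanishes on $(0,\limsup z_K(t))$. By \eqref{eq:lateral} and analyticity, $z_K(t)\to0$. Thus exactly $K$ zeros collapse to the origin, and the order is $K$ by Corollary \ref{cor:zeros}.
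\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Item (1) is Proposition \ref{prop:rates}, and item (3) is Proposition \ref{prop:exist}.

\emph{Item (2).} If $K=1$, then $a(t)/(T-t)\to\infty$. So $|da/dt|\le\sup|\bH|$ is unbounded. Let $K\ge2$, and put $\lambda=\sqrt{T-t}$. For $r\ge\lambda$, Lemma \ref{lem:int} and \eqref{eq:eta} give $|\bH|\le C\eta(3r)/r\le C$. For $r\le\lambda$, \eqref{eq:H} gives $|\bH|\le C+Cs/a$. By Lemma \ref{lem:b} and item (1),
\[
s/a\sim\lambda^{K-2}\quad(n\ge3),\qquad s/a\sim\lambda^{K-2}\,\tau^{(K-2)/(2K-2)}\quad(n=2).
\]
Both are bounded.

\emph{Item (4).} Let $u^1>u^2$ be two members of order at least $2$, with pinching times $T_1,T_2$. Then $T_1\ge T_2$. By the description of $M$ as an area, $M^1\ge M^2$ wherever both are defined.

We claim that $T_1\ne T_2$. Suppose both equal $T$. The limit graphs are ordered and are $C^1$ at the origin, so they have a common tangent there. Rotate it to be horizontal. On $\{\sqrt{T-t}\le r\le r_1\}$, the difference $f=\phi_+^1-\phi_+^2$ solves
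\[
f_t=r^{-1}(nf+\tilde q\,rf_r)_r ,
\]
where $|\tilde q-1|+r|\tilde q_r|$ is small if $r_1$ is small. It is positive there, up to and including time $T$, by the strong maximum principle. The function $B=r-(T-t)/r$ vanishes on $r=\sqrt{T-t}$. It is a subsolution, because $B_t-B_{rr}-\frac{n+1}rB_r\le-n/r$. So $f(r,T)\ge cr$. But \eqref{eq:eta} gives $|\phi^j_+(r,T)|\le Cr^{3/2}$. This proves the claim.

For $K\ge2$, the polynomial $h_K$ changes from negative to positive at its second zero. So for $t_*$ sufficiently negative there is $r_*$ with $P_K(r_*,t_*)>0>P_K(r_*,t_*-1)$. By Lemma \ref{lem:b}, each flow of order $K$ has an integer $j$ such that
\[
M(\lambda r_*,T+\lambda^2t_*)>0>M\big(\lambda r_*,T+\lambda^2(t_*-1)\big)\qquad\text{for all }\lambda\le1/j .
\]
Suppose uncountably many members have order at least $2$. Then uncountably many share the same $K$ and $j$. Their pinching times are distinct, so two of them satisfy $T_1-T_2=\lambda^2$ with $0<\lambda\le1/j$, and then $u^1>u^2$. At the point $(\lambda r_*,T_2+\lambda^2t_*)$ we obtain $M^2>0>M^1$, a contradiction.
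\end{proof}

\appendix
\section{Two Auxiliary Estimates}

\begin{lemma}\label{lem:BU}
Suppose that a neck flow with $I=\R$ pinches at $T$, and that $|xu_{xx}|$ is bounded for $|x|\ge1$. Then \textup{(N)} holds.
\end{lemma}

\begin{proof}
Otherwise $D(\cdot,T)\equiv0$ by analyticity. Write \eqref{eq:flow} as $u_t=k\,u_{xx}$, with $k=n^2r^{2n-2}/(1+u_x^2)$. For $x\ge1$ and $t\in[T/2,T]$,
\[
|D_t-kD_{xx}|\le Ck\big(|D_x|/x+|D|/x^2\big).
\]
The variable $\xi=\int_1^xk^{-1/2}dx$ is arclength on $\gamma(t)$. The curvature and normal velocity of $\gamma$ are $O(1/r)$. So $\partial_t\xi$ is bounded, by the first variation formula, and so is $\partial_\xi\log k$. As a function of $(\xi,t)$, therefore,
\[
|D_t-D_{\xi\xi}|\le C(|D|+|D_\xi|),\qquad|D|\le C(1+\xi)^n\qquad(\xi>0).
\]
By \cite[Theorem 5.1]{ESS}, a function on a half-space that satisfies this differential inequality, grows at most like $e^{C\xi^2}$, and vanishes at the final time, vanishes identically. So $D(x,t)=0$ for $x\ge1$ and $t\in(T/2,T)$. By analyticity $2u(0,t)=D(0,t)=0$, a contradiction.
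\end{proof}

\begin{lemma}\label{lem:p}
If $n\ge3$ and $K=1$, then, in the notation of Section \ref{sec:mod},
\[
|p_\pm|\le C(\alpha/y)^n(1+y)^{n+1}\qquad(2a\le r\le r_1).
\]
\end{lemma}

\begin{proof}
Let $p=p_\pm$ and $q=(1+p^2)^{-1}$. Differentiating \eqref{eq:polar} gives
\[
\cL_qp+2np/r^2=-2q^2p\,p_r^2 .
\]
So $|p|$ is a subsolution for $\cL_q+2n/r^2$. We claim that $B=r^{-n}(r^2+T-t)^{(n+1)/2}$ is a supersolution for every $q\in[0,1]$. Put $z=r^2/(r^2+T-t)$ and $\nu=rB_r/B=(n+1)z-n\le1$. Then
\[
\frac{r^2}B\Big(\cL_qB+\frac{2n}{r^2}B\Big)=n(2-\nu)-\frac{n+1}2z-q\big(\nu^2-2\nu+2(n+1)z(1-z)\big).
\]
This is affine in $q$. At $q=0$ it is at least $(n-1)/2$. At $q=1$ it equals $(n+1)z\big(n-\frac12-(n-1)z\big)>0$. This proves the claim.

Fix a time $t_0$ near $T$, and let $\alpha_0,\lambda_0$ be the values of $\alpha,\lambda$ at $t_0$. By Lemma \ref{lem:b}, $\alpha^2\sim s$. So \eqref{eq:growth} gives $c\le\alpha^n/\lambda\le C\alpha_0^n/\lambda_0$ for all $t$ between a fixed time $t_*$ and $t_0$. On $r=2a$ we have $|p|\le C$ and $B\ge c\lambda\alpha^{-n}$. On $r=r_1$ and at $t=t_*$ we have $|p|\le C$ and $B\ge c$. The maximum principle gives $|p|\le C\alpha_0^n\lambda_0^{-1}B$ for $t\le t_0$. At $t=t_0$ this is the assertion.
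\end{proof}

\end{document}
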